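\documentclass{article}

\usepackage{amssymb, amsmath}
\newcommand \la {\lambda}
\newcommand \La {\Lambda}
\newcommand \vp {\varphi}
\newcommand \eps {\varepsilon}
\newcommand \F {{\cal F}}
\newcommand \Adm {{\cal A}}
\newcommand \vol {\operatorname{vol}}
\newcommand \rank {\operatorname{rank}}
\newcommand \Out {\operatorname{Out}}
\newcommand \qed {\hfill $\square$\medskip}

\newtheorem {lemma} {Lemma}
\newtheorem {theorem} {Theorem}
\newtheorem {proposition} {Proposition}
\newtheorem {corollary} {Corollary}

\begin{document}
\title{Logarithmic asymptotics for conjugacy classes of fully irreducible
automorphisms of a free group, counted by stretch factor.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note determines, on the logarithmic scale, how many conjugacy classes of
fully irreducible outer automorphisms of a free group have stretch factor at most
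a given value. Such classes are the analogues, for the moduli space of metric
graphs, of periodic orbits of the Teichm{\"u}ller flow. Each gives rise to a closed
geodesic of the Lipschitz metric, whose period is the logarithm of the stretch
factor \cite{fm}.

Let $F_r$ be the free group of rank $r$. An element $\vp\in\Out(F_r)$ is
{\it fully irreducible} if no positive power of $\vp$ fixes the conjugacy class of
a nontrivial proper free factor. Its {\it stretch factor} is
$$
\la(\vp)=\sup_c\ \limsup_{k\to\infty}\|\vp^k(c)\|^{1/k},
$$
where $c$ runs over conjugacy classes of $F_r$ and $\|c\|$ is the cyclically reduced
length. Let $N_r(\La)$ be the number of conjugacy classes of fully irreducible
$\vp\in\Out(F_r)$ with $\la(\vp)\leq\La$. Let $W$ be Lambert's function, that is,
the inverse of $t\mapsto te^t$ on the positive half-line.

\begin{theorem}
\label{main}
Let $r\geq 3$. As $\La\to\infty$,
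$$
\log N_r(\La)=\La^{r-2}\,W\big(\La^{r-1/2}\big)+O\big(\La^{r-9/4}\log^2\La\big).
$$
\end{theorem}

{\bf Remark.} Since $W(x)=\log x-\log\log x+o(1)$, this gives
$$
\log N_r(\La)=\La^{r-2}\Big(\big(r-\tfrac12\big)\log\La-\log\log\La
-\log\big(r-\tfrac12\big)+o(1)\Big).
$$

On a fixed closed surface, the number of pseudo-Anosov classes of period at most
$T$ is exponential in $T$, and its asymptotics was found by Eskin and Mirzakhani
\cite{em}. Kapovich and Pfaff \cite{kp} discovered that free groups behave
differently. They proved that for $r\geq3$ there are constants $a,b,c>1$, depending
on $r$, such that
$$
c^{\,e^T}\leq N_r(e^T)\leq a^{\,b^T}
$$
for large $T$. They left open the true order of growth, beginning with the existence
and the value of the limit of $T^{-1}\log\log N_r(e^T)$. I know of no later
improvement of these bounds. Theorem \ref{main} shows that the limit is $r-2$, and
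also that $\log N_r(e^T)$ is not comparable to $b^T$ for any $b$. Counting by word
length in $\Out(F_r)$ is a different problem; for it see \cite{hk, choi, dy}.

The problem and parts of the proof have analogues in Bufetov's count \cite{bufetov} of periodic orbits
of the Teichm{\"u}ller flow by the norm of the renormalization matrix. Bufetov
writes a periodic orbit as a word in the Rauzy--Veech--Zorich induction. He then
makes an arbitrary word tractable by concatenating it with one fixed word, at a
controlled cost in the norm. Here Stallings folds take the place of the induction,
and the transition matrix of a graph map is the renormalization matrix.

For the lower bound, a long partial conjugation is concatenated with one fixed
automorphism, which by itself guarantees full irreducibility. (Kapovich and Pfaff
also combine a long word with a fixed automorphism, on a rose.) The cost is measured
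in a weighted norm, with weights depending on $\La$. This choice is what allows us
to control the period, which is far smaller than the logarithm of the usual norm.

For the upper bound, the word of folds is cut into a part ``at infinity'' and a
remainder. In contrast with \cite{bufetov}, the compact part is negligible: there
the norm is comparable to the stretch factor, and only $\exp(O(\La))$ graph maps
have norm $O(\La)$. The main term comes from a single excursion, during which a
long edge is folded along a very small subgraph of rank two. We bound the depth of
this excursion by pushing small subgraphs forward with a Lipschitz map, an idea that
appears in Bestvina's version \cite{bestvina} of an argument of Bers.

Our lower bound has the smaller error $O(\La^{r-3}\log\La)$. I do not know whether
the upper bound holds with that error.

\section{Graph maps and Stallings folds.}

Throughout, $r\geq3$ is fixed and $\La$ is large in terms of $r$. The letter $C$
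stands for a positive constant that depends only on $r$ and may change from line to
line. We put
$$
u=W(\La^{r-1/2}),\quad\text{so that}\quad ue^u=\La^{r-1/2},\quad
u=(r-\tfrac12)\log\La-O(\log\log\La).
$$

\subsection{Graphs and subgraphs.}

A {\it graph} is a finite connected metric graph of rank $r$ in which every vertex
has valence at least $3$. It has at most $3r-3$ edges. The length of a path $\gamma$
is written $|\gamma|$, and the number of edges in an edge path is written
$\|\gamma\|$. To {\it tighten} a path or a loop is to replace it by the reduced path
or cyclically reduced loop homotopic to it.

A {\it subgraph} is a finite union of compact connected subsets; it may contain
parts of edges. Its total length is denoted by $\vol$. An $L$-Lipschitz map takes
subgraphs to subgraphs and multiplies their volume by at most $L$. The fundamental
group of a connected subgraph is a free factor. A subgraph {\it carries} a subgroup
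if that subgroup is conjugate into the fundamental group of one of its components.
Set
$$
a(X)=\min\{\vol A:\ A\subset X\ \text{is a connected subgraph of rank at least}\ 2\}.
$$
The minimum is attained on a subgraph of rank exactly $2$.

A homotopy equivalence $g:X\to X$ determines a conjugacy class in $\Out(F_r)$, and
we call $g$ fully irreducible if that class is. The stretch factor of the class is
at most the Lipschitz constant of $g$. We call $X$ a {\it $\La$-graph} if it admits
a fully irreducible $\La$-Lipschitz homotopy equivalence $X\to X$.

The next statement is proved in the Appendix.

\begin{proposition}
\label{fill}
Let $g:X\to X$ be fully irreducible, and let $K_0$ be a nonempty subgraph all of
whose components have rank at least $2$. Suppose that a subgraph $K$ carries
$g_*^k\pi_1(A)$ for every component $A$ of $K_0$ and every
$0\leq k\leq r-1+\chi(K_0)$. Then $K=X$.
\end{proposition}

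\subsection{Transition matrices.}

Suppose that $f:\Gamma\to\Gamma$ sends vertices to vertices and edges to nontrivial
reduced edge paths. Its {\it transition matrix} records how many times $f(e)$
crosses $e'$, in either direction. We need the following part of the train track
theorem.

\begin{theorem}[Bestvina--Handel \cite{bh}]
\label{bhthm}
Every fully irreducible $\vp$ is represented by such a map $f$, on a graph without
vertices of valence $1$ or $2$, whose transition matrix is irreducible and has
spectral radius $\la(\vp)>1$.
\end{theorem}

Write $\la=\la(\vp)$ and assume $\la\leq\La$. By the Perron--Frobenius theorem, the
matrix determines a unique metric of volume $1$ on $\Gamma$ with $|f(e)|=\la|e|$ for
all edges $e$. If $f(e)$ crosses $e'$, then $|e'|\leq\La|e|$. Irreducibility now
shows that all edges have length at least $\La^{-C}$. Hence all entries of the
matrix are at most $\La^C$, and there are at most $\La^C$ possibilities for the pair
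formed by $\Gamma$ and the matrix.

We shall also use Cooper's {\it bounded cancellation lemma} \cite{cooper}, in the
following form. For every cellular homotopy equivalence $h$ of graphs there is a
constant $B$ with this property. Given disjoint subpaths of a cyclically reduced loop
$\gamma$, tighten their images and delete $B$ edges at each end. What remains
appears as disjoint subpaths of the tightened loop $h(\gamma)$.

\subsection{Periodic orbits as sequences of folds.}

\begin{proposition}
\label{folds}
Let $\vp$ be fully irreducible, with $\la=\la(\vp)\leq\La$. There are an integer
$n\geq1$, graphs $X_m$, and $1$-Lipschitz homotopy equivalences
$p_m:X_m\to X_{m+1}$, $m\in{\mathbb Z}$, with the following properties.
\begin{enumerate}
\item $X_{m+n}$ is $X_m$ with the metric divided by $\la$, and $p_{m+n}=p_m$. The
composition of any $n$ consecutive maps represents the conjugacy class of $\vp$.
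\item The tightened image under $p_m$ of an edge crosses each edge of $X_{m+1}$ at
most twice.
\item The number $\la$ and the isometry types of the graphs $X_m$,
$0\leq m\leq 2n$, belong to sets of cardinality at most $\La^C$ which do not depend
on $\vp$.
\end{enumerate}
\end{proposition}

Proof. Take $f:\Gamma\to\Gamma$ as above, linear on edges. Multiply the metric of
the source by $\la$ and subdivide it at the preimages of the vertices. The result
$Y_0$ has at most $\La^C$ edges, and $f$ maps each of them isometrically onto an
edge of $\Gamma$. By Stallings \cite{stallings}, $f$ factors as
$$
Y_0\to Y_1\to\dots\to Y_n\to\Gamma .
$$
Here the last map is an immersion, and each of the others is a {\it fold}: it
identifies two edges with the same origin and the same image in $\Gamma$. As $f$ is
a homotopy equivalence, so is every fold, and the immersion is an isomorphism. We
have $n\geq1$ because $\la>1$.

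Obtain $X_m$ from $Y_m$ by removing the hanging trees and erasing the vertices of
valence $2$. Let $p_m$ be the fold followed by the retraction onto $X_{m+1}$, and
extend the sequence periodically. Property 1 is then clear. Property 2 holds because
a fold is at most two-to-one. For $0\leq m\leq n$, every edge length of $X_m$ is a
combination of the edge lengths of $\Gamma$ with integer coefficients between $0$
and $\La^C$. This gives Property 3. \qed

Each $X_m$ is a $\La$-graph. A homotopy equivalence between graphs is surjective,
so $\vol X_m$ is nonincreasing in $m$.

\section{Counting admissible words.}

Let $G$ be the graph with vertices $o_0,\dots,o_{r-1}$, a loop $x_k$ at each $o_k$,
and an edge $e_k$ from $o_k$ to $o_{k+1}$ for $0\leq k\leq r-2$. A bar denotes
reversal. A {\it word} is a sequence $w=(\alpha_1,\beta_1,\dots,\alpha_N,\beta_N)$
of nonzero integers, with $N\geq1$. To a word we attach the map $f_w:G\to G$ given by
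\begin{align*}
f_w(x_k)&=x_{k+1}\quad(k\leq r-2), &
f_w(x_{r-1})&=x_1\bar e_0x_0e_0x_1^7,\\
f_w(e_k)&=e_{k+1}\quad(k\leq r-3), &
f_w(e_{r-2})&=P\,\prod_{i=1}^N x_1^{\alpha_i}e_1x_2^{\beta_i}\bar e_1 .
\end{align*}
Here $P=\bar e_{r-2}x_{r-2}\bar e_{r-3}\cdots x_2\bar e_1$; for $r=3$ this means
$P=\bar e_1$.

Identify $F_r$ with $\pi_1(G,o_0)$, with the basis
$y_k=e_0\cdots e_{k-1}x_k\bar e_{k-1}\cdots\bar e_0$, $0\leq k\leq r-1$. The map
$\gamma\mapsto e_0f_w(\gamma)\bar e_0$ induces the endomorphism
\begin{equation}
\label{Phi}
\Phi_w(y_k)=y_{k+1}\quad(k\leq r-2),\qquad \Phi_w(y_{r-1})=U_wzU_w^{-1},
\end{equation}
where
$$
z=y_1y_0y_1^7,\qquad U_w=y_{r-2}\cdots y_2\prod_{i=1}^Ny_1^{\alpha_i}y_2^{\beta_i},
$$
and the prefix $y_{r-2}\cdots y_2$ is empty for $r=3$.

Let $Q$ be the automorphism with $Q(y_k)=y_{k+1}$ for $k\leq r-2$ and $Q(y_{r-1})=z$.
Then $\Phi_w$ is the composition of the fixed automorphism $Q$ with a partial
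conjugation, which conjugates $y_{r-1}$ by the element $Q^{-1}(U_w)$ of
$\langle y_0,\dots,y_{r-2}\rangle$ and fixes the other generators. So $\Phi_w$ is an
automorphism, and it determines $w$. Denote its outer class by $\vp_w$.

Put
$$
\eps=\frac{2}{\La^r-8\La-1},\qquad \ell_0=\La^{r-2}-2\La^{r-3}.
$$
The word $w$ is {\it admissible} if
$$
\sum_{i=1}^N\big(2+\eps|\alpha_i|+\eps\La|\beta_i|\big)\leq\ell_0 .
$$
Let $\Adm(\La)$ be the finite set of admissible words.

\begin{proposition}
\label{family}
Every $\vp_w$ is fully irreducible. If $w$ is admissible, then $\la(\vp_w)\leq\La$.
\end{proposition}

Proof. We use a homological criterion in the spirit of Gersten and Stallings
\cite{gs}. On ${\mathbb Z}^r$ the automorphism $\Phi_w$ acts as $Q$ does, with
characteristic polynomial $t^r-8t-1$. By Rouch{\'e}'s theorem, one root lies inside
the unit circle and all the others lie outside it. Suppose that a positive power of
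$\vp_w$ fixes the class of a nontrivial proper free factor. That power preserves a
nontrivial proper direct summand of ${\mathbb Z}^r$, and it has determinant $\pm1$
both on the summand and on the quotient. On one of the two, however, all eigenvalues
have modulus greater than $1$. This is a contradiction.

Give $G$ the metric $|e_k|=\La^k$, $|x_k|=\eps\La^k$. Then
$$
|f_w(x_{r-1})|=8\eps\La+\eps+2=\La|x_{r-1}|,
$$
and, for admissible $w$,
$$
|f_w(e_{r-2})|\leq|P|+\La\ell_0\leq 2\La^{r-2}+\La\ell_0=\La|e_{r-2}|.
$$
The other edges are stretched by exactly $\La$. Thus $f_w$, made linear on edges, is
$\La$-Lipschitz. \qed

\begin{lemma}
\label{words}
We have $\log\#\Adm(\La)\geq\La^{r-2}u-C\La^{r-3}\log\La$.
\end{lemma}

Proof. Let $N$ be the largest integer with $2N(1+u^{-1}+\eps\La)\leq\ell_0$. Since
$N\eps\La\leq C$, we have $2N(1+u)\geq u(\ell_0-C)$. Consider the simplex of points
with nonnegative real coordinates $\alpha_i,\beta_i$, $1\leq i\leq N$, for which
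$$
\sum_i(\eps\alpha_i+\eps\La\beta_i)\leq 2N/u.
$$
Replacing each coordinate $t$ by $\lfloor t\rfloor+1$ increases the sum by at most
$2N\eps\La$. After this, any choice of signs gives an admissible word. So
$\#\Adm(\La)$ is at least $4^N$ times the volume of the simplex:
$$
\#\Adm(\La)\geq\frac{(2N)^{2N}}{(2N)!}\Big(\frac{2}{u\eps\sqrt\La}\Big)^{2N}
\geq\La^{-C}\Big(\frac{2e}{u\eps\sqrt\La}\Big)^{2N}.
$$
Now $2/(\eps\sqrt\La)=ue^u(1-O(\La^{1-r}))$ and $2N\leq\La^{r-2}$. Therefore
$$
\log\#\Adm(\La)\geq 2N(1+u)-C\log\La\geq u\ell_0-C\log\La ,
$$
which is the required estimate. \qed

Different words may code the same conjugacy class. The next lemma shows that the
resulting loss is only polynomial, and the one after it gives the matching upper
bound.

\begin{lemma}
\label{mult}
A conjugacy class in $\Out(F_r)$ contains $\vp_w$ for at most $\La^C$ admissible
words $w$.
\end{lemma}

\begin{lemma}
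\label{upper}
We have $\log N_r(\La)\leq\La^{r-2}u+C\La^{r-9/4}\log^2\La$.
\end{lemma}

These two lemmas are proved in the next two sections. Proposition \ref{family} and
Lemma \ref{mult} give $N_r(\La)\geq\La^{-C}\#\Adm(\La)$, so Lemmas \ref{words} and
\ref{upper} yield Theorem \ref{main}.

\begin{corollary}
The formula of Theorem \ref{main} remains true if $N_r(\La)$ is replaced by either
of the following:
\begin{enumerate}
\item the number of isomorphism classes of groups $F_r\rtimes_\vp{\mathbb Z}$ with
$\vp$ fully irreducible and $\la(\vp)\leq\La$;
\item the largest number of fully irreducible conjugacy classes that share one
stretch factor $\la\leq\La$.
\end{enumerate}
\end{corollary}

Proof. Both numbers are at most $N_r(\La)$. Since $1$ is not a root of $t^r-8t-1$,
the group $F_r\rtimes_{\vp_w}{\mathbb Z}$ has only one epimorphism onto
${\mathbb Z}$ up to sign, with kernel $F_r$. The group therefore determines $\vp_w$
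up to conjugacy and inversion, which proves the first claim. The second follows
because there are at most $\La^C$ stretch factors not exceeding $\La$. \qed

\section{Proof of Lemma \ref{mult}.}

\subsection{Leaf segments and repeated loops.}

Call a reduced edge path in $G$ {\it legal} if no two consecutive edges of it are
both of the form $e_k$ or $\bar e_k$. Under any $f_w$, the image of every edge is
legal. The image of $x_k$ begins and ends with a positively oriented loop, and the
image of $e_k$ begins and ends with an edge which is not a loop. It follows that
$f_w$ takes legal paths to legal paths, with no cancellation. In particular, all
paths $f_w^k(e)$ are reduced and all loops $f_w^k(x_0)$ are cyclically reduced.

The transition matrix of $f_w$ is irreducible, as the chains
$$
x_0\to\dots\to x_{r-1}\to x_0,\qquad x_{r-1}\to e_0\to\dots\to e_{r-2}\to x_1
$$
show. It is not a permutation matrix, so $\|f_w^k(e)\|\to\infty$ for every edge $e$.

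Fix an admissible word $w$, and write $f=f_w$, $\vp=\vp_w$ and
$D=\max_e\|f(e)\|$. Then $D\leq\La^C$. A {\it leaf segment} is a subpath of
$f^k(e)$ for some $k\geq0$ and some oriented edge $e$. (These are the segments of
the attracting lamination of \cite{bfh97}.) A cyclically reduced edge loop $c$,
taken up to rotation, is {\it repeated} if it is not a proper power and the periodic
path $\cdots ccc\cdots$ contains a leaf segment with $5\|c\|$ edges.

\begin{proposition}
\label{few}
For every integer $L\geq1$, at most $\La^C$ repeated loops satisfy
$L\leq\|c\|<DL$.
\end{proposition}

Proof. We first show, by the usual argument for substitutions, that there are at
most $\La^CL$ leaf segments with $L$ edges. For any two edges $e,e'$, some path
$f^m(e)$ with $m\leq 2r$ crosses $e'$. Hence
$$
\|f^k(e')\|\leq\|f^{k+m}(e)\|\leq D^{2r}\|f^k(e)\|\quad\text{for all }k.
$$
Take the least $k$ such that $\|f^k(e)\|\geq L$ for all $e$. Then
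$\|f^k(e)\|\leq D^{2r+1}L$ for all $e$. Every edge is crossed by the image of some
edge, so every leaf segment lies in $f^k(\gamma)$ for some edge path $\gamma$. If
the segment has $L$ edges, one can take $\|\gamma\|\leq2$. The bound follows.

Now let $c$ be repeated, with $L\leq\|c\|<2L$. The subpaths of $\cdots ccc\cdots$
with $4L$ edges are leaf segments. There are $\|c\|\geq L$ of them, because $c$ is
not a proper power. By the theorem of Fine and Wilf \cite{fw}, a string of length at
least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$. So different loops $c$
in this range have no such subpath in common, and there are at most $\La^C$ of them.
The interval $[L,DL)$ is covered by $C\log\La$ ranges of this kind. \qed

\subsection{Conjugating elements.}

In this subsection $w'$ is a second admissible word, $f'=f_{w'}$ and
$\vp'=\vp_{w'}$, and $\theta\in\Out(F_r)$ satisfies $\theta\vp'\theta^{-1}=\vp$.
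Square brackets denote conjugacy classes in $F_r$.

\begin{proposition}
\label{transfer}
Let $c_k$ be the cyclically reduced loop in $G$ representing $\vp^k\theta[y_0]$.
Then $\|c_k\|\to\infty$, and $c_k$ is repeated for all sufficiently large $k$.
\end{proposition}

Proof. Let $h:G\to G$ be a cellular map representing $\theta$, with bounded
cancellation constant $B$. Since $\vp^k\theta=\theta(\vp')^k$, the loop $c_k$ is
obtained by tightening $h((f')^k(x_0))$. An automorphism distorts cyclically reduced
lengths by a bounded factor, so $\|c_k\|\to\infty$. The loop $c_k$ represents an
element of a basis, so it is not a proper power.

Put $t=\|c_0\|$. Every $c_j$ is obtained by tightening $f^j(c_0)$. It can therefore
be cut at no more than $t$ vertices into leaf segments.

The path $f'(x_{r-1})$ contains $x_1^7$. So, for some $m$, the loop $(f')^m(x_0)$
contains $t+1$ disjoint subpaths of the form $x_1^{\pm7}$. Let $k\geq1$ be such that
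$\|c_k\|\geq B$. As $x_1=f'(x_0)$, the loop $(f')^{m+k-1}(x_0)$ contains $t+1$
disjoint subpaths of the form $\big((f')^k(x_0)\big)^{\pm7}$. The tightened image of
each of them under $h$ contains seven consecutive copies of a rotation of
$c_k^{\pm1}$. By bounded cancellation, $c_{m+k-1}$ contains $t+1$ disjoint subpaths
with $5\|c_k\|$ edges, each of which lies in $\cdots c_kc_kc_k\cdots$ or in its
reverse. One of these has no cut vertex in its interior, and so it is a leaf
segment. The reverse of a leaf segment is a leaf segment, so $c_k$ is repeated. \qed

\begin{proposition}
\label{rigid}
For a given admissible $w$, there are at most $\La^C$ admissible words $w'$ for
which the conjugating element $\theta$ can be chosen with $\theta[y_0]=[y_0]$.
\end{proposition}

Proof. For such a $\theta$ we have $\theta(\vp')^k[y_0]=\vp^k[y_0]$ for all $k$.
Taking $k=0,1,r$ and using (\ref{Phi}), we see that $\theta$ fixes $[y_0]$, $[y_1]$
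and $[z]=[y_0y_1^8]$. Choose a representative $\Theta$ of $\theta$ with
$\Theta(y_0)=y_0$ and $\Theta(y_1)=gy_1g^{-1}$, where the reduced word $g$ neither
begins with $y_0^{\pm1}$ nor ends with $y_1^{\pm1}$. The word $y_0gy_1^8g^{-1}$ is
cyclically reduced and conjugate to $y_0y_1^8$, so $g=1$. Thus $\Theta$ fixes $y_0$,
$y_1$ and $z$.

There is $b\in F_r$ such that
\begin{equation}
\label{conj}
\Theta\Phi_{w'}(y)=b\,\Phi_w\Theta(y)\,b^{-1}\quad\text{for all }y\in F_r.
\end{equation}
For $y=y_0$ this says that $b$ commutes with $y_1$, so $b=y_1^m$ for some integer
$m$. Put $g_k=y_1^m\cdots y_{k-1}^m$, with $g_1=1$. Applying (\ref{conj}) to
$y_1,\dots,y_{r-2}$ in turn gives $\Theta(y_k)=g_ky_kg_k^{-1}$ for
$1\leq k\leq r-1$. So $\Theta$ is determined by $m$. By (\ref{conj}), the word $w'$
is then determined by $w$ and $m$.

It remains to bound $m$. For $y=y_{r-1}$, equation (\ref{conj}) says that
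$\Theta(U_{w'})^{-1}g_rU_w$ commutes with $z$. This element is therefore a power of
$z$. It also lies in $\langle y_1,\dots,y_{r-1}\rangle$, so it is trivial. Comparing
the exponent sums of $y_1$, we get $m=\sum\alpha_i'-\sum\alpha_i$. Admissibility
gives $|m|\leq\La^C$. \qed

We can now finish the proof of Lemma \ref{mult}. Let $w_1,\dots,w_M$ be the
admissible words for which $\vp_{w_i}$ is conjugate to $\vp$, and choose $\theta_i$
with $\theta_i\vp_{w_i}\theta_i^{-1}=\vp$. Each $\theta_i$ may be replaced by
$\vp^k\theta_i$. In Proposition \ref{transfer} we have $\|c_{k+1}\|\leq D\|c_k\|$.
So, for one sufficiently large $L$, we can arrange that every $\theta_i[y_0]$ is
represented by a repeated loop with $L\leq\|c\|<DL$. By Proposition \ref{few}, the
classes $\theta_i[y_0]$ then take at most $\La^C$ values.

If $\theta_i[y_0]=\theta_j[y_0]$, then $\theta_i^{-1}\theta_j$ fixes $[y_0]$ and
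conjugates $\vp_{w_j}$ to $\vp_{w_i}$. By Proposition \ref{rigid}, applied to $w_i$,
each value is taken at most $\La^C$ times. Hence $M\leq\La^C$. \qed

\section{Proof of Lemma \ref{upper}.}

\subsection{Paths in a $\La$-graph.}

\begin{proposition}
\label{paths}
There is a number $\omega=u+C\La^{-1/4}\log\La$ such that, in any $\La$-graph $X$
and for any $\ell\geq0$, the number of reduced edge paths of length at most $\ell$
does not exceed
$$
\La^C\exp\big(\omega\ell/a(X)\big).
$$
\end{proposition}

Proof. Write $a=a(X)$. Let $\sigma_0$ be a shortest embedded cycle in $X$, and let
$s\leq a$ be its length.

\medskip
{\it Case 1: $s\geq a\La^{3/4-r}$.} A reduced edge path of length less than $a$ lies
in a connected union of edges of rank at most $1$. It is determined by that union,
by its endpoints and by a winding number. So there are at most $Ca/s$ such paths.

Cut an arbitrary reduced edge path of length at most $\ell$ into pieces, ending each
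piece as soon as its length reaches $a$. There are at most $\ell/a+1$ pieces, and
each is a path of length less than $a$ followed by at most one edge. The number of
paths is thus at most
$$
(Ca/s)^{\ell/a+1}\leq\big(C\La^{r-3/4}\big)^{\ell/a+1}.
$$
This suffices, since $\log(C\La^{r-3/4})\leq u$.

\medskip
{\it Case 2: $s<a\La^{3/4-r}$.} Let $g:X\to X$ be fully irreducible and
$\La$-Lipschitz, and let $\sigma_k$ be the tightened loop $g^k(\sigma_0)$. Each
$\sigma_k$ represents an element of a basis. No two of them agree, even up to
orientation, since otherwise a free factor of rank $1$ would be periodic.

The loops $\sigma_0,\dots,\sigma_{r-1}$ have total length at most
$2\La^{r-1}s<2a\La^{-1/4}$. So every component of their union has rank $1$, and they
are $r$ pairwise disjoint embedded cycles. Since $X$ has rank $r$, collapsing each of
them to a point turns $X$ into a tree.

Let $b$ be the least distance between two of these cycles. Two cycles together with
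an arc joining them have volume at least $a$, whence
\begin{equation}
\label{bar}
b\geq a(1-2\La^{-1/4}).
\end{equation}
The loop $\sigma_r$ differs from all the $\sigma_k^{\pm1}$ with $k<r$, and it is not
a proper power. It must therefore meet two of the cycles, so $|\sigma_r|\geq2b$.
Since $\sigma_r$ is homotopic to $g^{r-k}(\sigma_k)$, we obtain
\begin{equation}
\label{cycles}
|\sigma_k|\geq 2b\La^{k-r},\qquad 0\leq k\leq r-1 .
\end{equation}

Put $u'=u+\La^{-1/4}$, and give a path $\gamma$ the weight $\exp(-u'|\gamma|/b)$. By
(\ref{cycles}), the reduced paths inside $\sigma_k$ between two given points have
total weight at most
$$
\frac{2}{1-\exp(-u'|\sigma_k|/b)}\leq2+\frac{2b}{u'|\sigma_k|}\leq\zeta_k,
\qquad \zeta_k=(1+\La^{-1/2})\frac{\La^{r-k}}{u'} .
$$

A {\it visit} of a reduced edge path is a maximal subpath, possibly a single vertex,
contained in one of the cycles. Between two consecutive visits the path follows a
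reduced path in the tree. It therefore joins two different cycles, along an arc which
is determined by them and has length at least $b$. The portions before the first
visit and after the last one, together with the endpoints of the path, can be chosen
in at most $C$ ways. At most $C$ paths have no visit. Consequently, the paths that
visit the cycles with indices $k_1,\dots,k_M$, in this order, have total weight at
most
$$
Ce^{-(M-1)u'}\zeta_{k_1}\cdots\zeta_{k_M}\leq
C\zeta_0\prod_{i=1}^{M-1}e^{-u'}\sqrt{\zeta_{k_i}\zeta_{k_{i+1}}} .
$$
For a fixed $k$, at most one index $l\neq k$ has $k+l=1$, and all the others have
$k+l\geq2$. So
$$
\sum_{l\neq k}e^{-u'}\sqrt{\zeta_k\zeta_l}\leq
(1+C\La^{-1/2})\frac{\La^{r-1/2}}{u'e^{u'}}\leq
(1+C\La^{-1/2})e^{-\La^{-1/4}}\leq1-\tfrac12\La^{-1/4}.
$$
Summing over the indices and over $M$, we find that all reduced edge paths together
have weight at most $\La^C$. Hence at most $\La^C\exp(u'\ell/b)$ of them have length
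at most $\ell$. It remains to apply (\ref{bar}). \qed

\begin{corollary}
\label{maps}
Let $X$ be a graph and $Y$ a $\La$-graph.
\begin{enumerate}
\item The $1$-Lipschitz maps $X\to Y$ fall into at most
$\La^C\exp(\omega\vol X/a(Y))$ homotopy classes.
\item The maps $X\to Y$ under which the tightened image of each edge crosses each
edge of $Y$ at most twice fall into at most $C$ homotopy classes.
\end{enumerate}
\end{corollary}

Proof. Tighten the image of each edge $e$ of $X$, keeping its endpoints fixed, and
discard the incomplete edges at its two ends. This leaves a reduced edge path
$\gamma_e$, possibly empty. Now slide the image of each vertex of $X$, inside an edge
of $Y$, to a vertex. The image of $e$ becomes homotopic to $\gamma_e$ with at most
one edge added at each end. So the paths $\gamma_e$ determine the homotopy class of
the map up to $C$ possibilities. In the first case $|\gamma_e|\leq|e|$, and we apply
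Proposition \ref{paths} to each of the at most $3r-3$ edges. In the second case
$\|\gamma_e\|\leq C$. \qed

\subsection{The part of an orbit ``at infinity''.}

\begin{proposition}
\label{dichotomy}
Let $p:X\to Y$ and $q:Y\to X$ be homotopy equivalences of graphs. Assume that $p$ is
$1$-Lipschitz, $q$ is $\La$-Lipschitz, and $qp$ is fully irreducible. Then
$$
\vol Y\leq4\La^{r-3}a(X)\qquad\text{or}\qquad
\vol X\leq a(X)+(\La+\dots+\La^{r-2})\,a(Y).
$$
\end{proposition}

Proof. Choose connected subgraphs $A\subset X$ and $B\subset Y$ of rank $2$ with
volumes $a(X)$ and $a(Y)$. The subgraph $p(A)$ is connected and has rank at least
$2$, so $a(Y)\leq\vol p(A)\leq a(X)$. Thus $K=p(A)\cup B$ has volume at most $2a(X)$,
and all its components have rank at least $2$.

Suppose that $\chi(K)\leq-2$. The map $pq$ is fully irreducible and
$\La$-Lipschitz. By Proposition \ref{fill}, the subgraphs $(pq)^k(K)$,
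$0\leq k\leq r-3$, cover $Y$. This gives the first inequality.

Otherwise $K$ is connected and has rank $2$. Up to conjugacy, $p_*\pi_1(A)$ and
$\pi_1(B)$ are free factors of rank $2$ contained in $\pi_1(K)$, so both equal
$\pi_1(K)$. Put $g=qp$. For $k\geq1$, the group $g_*^k\pi_1(A)$ is then carried by
$g^{k-1}q(B)$, whose volume is at most $\La^ka(Y)$. Proposition \ref{fill} with
$K_0=A$ gives
$$
X=A\cup q(B)\cup gq(B)\cup\dots\cup g^{r-3}q(B),
$$
and the second inequality follows. \qed

Take the sequence $(X_m)$ of Proposition \ref{folds}, and write $v_m=\vol X_m$ and
$a_m=a(X_m)$. Call the index $m$ {\it thin} if
$$
v_m\geq\La^{r-9/4}a_m .
$$
This condition depends only on $m$ modulo $n$. We now show that all thin indices of
a period can be placed in a single stretch, to which the second inequality above
applies.

\begin{proposition}
\label{excursion}
There are indices $0\leq i<n$ and $i\leq j<i+n$ such that no index strictly between
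$j$ and $i+n$ is thin, and
\begin{equation}
\label{depth}
v_i\leq(1+3\La^{-3/4})\La^{r-2}a_j .
\end{equation}
\end{proposition}

Proof. If there is no thin index, take $i=j=0$. Assume from now on that thin indices
exist.

Let $i\leq j\leq i+n$ be any two thin indices. Apply Proposition \ref{dichotomy} to
the map $X_i\to X_j$ and to the map $X_j\to X_{i+n}$ followed by the rescaling onto
$X_i$. Since $a_i\leq\La^{9/4-r}v_i\leq\La^{-3/4}v_i$, one of the following holds:
\begin{itemize}
\item[(a)] $v_j\leq4\La^{-3/4}v_i$;
\item[(b)] inequality (\ref{depth}) is true, and therefore
$v_i\leq2\La^{1/4}v_j$.
\end{itemize}

Fix a thin index $k$. Let $j$ be the last thin index in $[k,k+n)$ with
$v_j\geq\La^{-1/2}v_k$, and let $i+n$ be the first thin index after $j$. Then $i$ is
thin, and $i\leq k\leq j<i+n$.

For the pair $(k,j)$ alternative (a) fails, so $v_k\leq2\La^{1/4}v_j$. If $i<k$, then
$v_{i+n}<\La^{-1/2}v_k$ by the choice of $j$. In that case (b) fails for the pair
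$(k,i+n)$, and (a) gives
$$
v_i=\la v_{i+n}\leq4\La^{1/4}v_k .
$$
The inequality $v_i\leq4\La^{1/4}v_k$ is trivial if $i=k$. Hence
$v_i\leq8\La^{1/2}v_j$. This excludes (a) for the pair $(i,j)$, so (\ref{depth})
holds. Finally, shift $i$ and $j$ by the same multiple of $n$ to get $0\leq i<n$.
\qed

\subsection{The remaining part of the orbit.}

Let $\vp$ be fully irreducible with $\la(\vp)\leq\La$, and take $i,j$ from
Proposition \ref{excursion}. We cut the composition $X_i\to X_{i+n}$ into
{\it stages}. The first stage is $X_i\to X_j$. After it, stages of two kinds
alternate until the index $i+n$ is reached, beginning with a short one:
\begin{itemize}
\item a {\it short} stage is a single map $p_m$;
\item a {\it long} stage, starting from $X_m$, ends at $X_{m'}$, where $m'$ is the
largest index in $[m,i+n)$ with $v_{m'}\geq v_m/2$.
\end{itemize}
A long stage and the short stage after it either reach $i+n$ or divide the volume by
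more than $2$. Since $v_{i+n}\geq v_i/\La$, there are at most $C\log\La$ stages. The
end $m'$ of a long stage lies strictly between $j$ and $i+n$, so it is not thin, and
\begin{equation}
\label{long}
v_m/a_{m'}\leq2v_{m'}/a_{m'}\leq2\La^{r-9/4}.
\end{equation}

The conjugacy class of $\vp$ is determined by the list of graphs at the ends of the
stages and by the homotopy classes of the stages, the last graph being identified
with the first by rescaling. By Proposition \ref{folds}, at most $\La^{C\log\La}$
lists occur. Fix one that occurs. Corollary \ref{maps}, together with (\ref{depth})
and (\ref{long}), bounds the number of homotopy classes
\begin{itemize}
\item by $\La^C\exp\big(\omega(1+3\La^{-3/4})\La^{r-2}\big)$ for the first stage;
\item by $C$ for each short stage;
\item by $\La^C\exp\big(2\omega\La^{r-9/4}\big)$ for each long stage.
\end{itemize}
Multiplying these bounds, we get
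$$
\log N_r(\La)\leq\omega(1+3\La^{-3/4})\La^{r-2}+C\omega\La^{r-9/4}\log\La
+C\log^2\La .
$$
Since $\omega=u+C\La^{-1/4}\log\La$ and $u\leq C\log\La$, the right-hand side is at
most $\La^{r-2}u+C\La^{r-9/4}\log^2\La$. This establishes Lemma \ref{upper} and,
with it, Theorem \ref{main}. \qed

\section{Appendix: Free factor systems.}

Here we prove Proposition \ref{fill}. A {\it free factor system} is a set
$\F=\{[A_1],\dots,[A_k]\}$ of conjugacy classes of nontrivial subgroups such that
$A_1*\dots*A_k$ is a free factor of $F_r$. The noncontractible components of a
subgraph define such a system. We say that $\F$ {\it carries} $\F'$ if each member
of $\F'$ is conjugate into a member of $\F$. For two systems $\F$ and $\F'$, the
nontrivial intersections of members of $\F$ with conjugates of members of $\F'$ form
a free factor system $\F\wedge\F'$; see \cite[Section 2.6]{bfh00}. It is carried by
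both, and it carries every system that both carry.

Call $\F$ {\it large} if it is nonempty and all its members have rank at least $2$.
Put
$$
\kappa(\F)=\sum_i(\rank A_i-1).
$$

\begin{lemma}
\label{mono}
If $\F$ and $\F'$ are large and $\F$ carries $\F'$, then
$\kappa(\F')\leq\kappa(\F)$, with equality only if $\F'=\F$.
\end{lemma}

Proof. The images of the members of $\F'$ in $H_1(F_r)$ form a direct sum. So the
members of $\F'$ that are conjugate into a given member $A$ of $\F$ have total rank
at most $\rank A$. They contribute at most $\rank A-1$ to $\kappa(\F')$. Since
$\rank A\geq2$, equality requires that there be exactly one of them and that it have
the same rank as $A$. Being a free factor, it is then conjugate to $A$. \qed

\begin{lemma}
\label{chain}
Let $\vp$ be fully irreducible. Let $\F_0$ and $\F\neq\{[F_r]\}$ be large systems
such that $\F$ carries $\vp^k\F_0$ for $0\leq k\leq m$. Then
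$$
\kappa(\F_0)+m\leq\kappa(\F)\leq r-2 .
$$
\end{lemma}

Proof. The right inequality, and the left one for $m=0$, follow from Lemma
\ref{mono}. We proceed by induction on $m$. For $m\geq1$, let $\F'$ consist of the
members of $\F\wedge\vp^{-1}\F$ that have rank at least $2$. It carries $\vp^k\F_0$
for $0\leq k\leq m-1$, and it is carried by both $\F$ and $\vp^{-1}\F$.

If $\kappa(\F')=\kappa(\F)$, then Lemma \ref{mono} gives $\F=\F'=\vp^{-1}\F$. A
positive power of $\vp$ then fixes each member of $\F$, contrary to full
irreducibility. So $\kappa(\F')\leq\kappa(\F)-1$, and the inductive hypothesis for
$\F'$ completes the proof. \qed

In the setting of Proposition \ref{fill}, let $\F_0$ be the system defined by $K_0$,
so that $\kappa(\F_0)=-\chi(K_0)$. Let $\F$ be the system defined by the components
of $K$ of rank at least $2$. It carries $g_*^k\F_0$ for
$0\leq k\leq r-1-\kappa(\F_0)$. By Lemma \ref{chain}, this forces $\F=\{[F_r]\}$. So
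$K$ has a component of rank $r$. As $X$ has no vertices of valence $1$, we conclude
that $K=X$. \qed

\begin{thebibliography}{99}

\bibitem{bufetov}
A.~I. Bufetov, Logarithmic asymptotics for the number of periodic orbits of the
Teichm{\"u}ller flow on Veech's space of zippered rectangles, Mosc. Math. J. 9
(2009), 245--261.

\bibitem{kp}
I. Kapovich, C. Pfaff, Counting conjugacy classes of fully irreducibles: double
exponential growth, Geom. Dedicata 218 (2024); arXiv:1801.07471.

\bibitem{em}
A. Eskin, M. Mirzakhani, Counting closed geodesics in moduli space, J. Mod. Dyn. 5
(2011), 71--105.

\bibitem{bh}
M. Bestvina, M. Handel, Train tracks and automorphisms of free groups, Ann. of Math.
(2) 135 (1992), 1--51.

\bibitem{stallings}
J.~R. Stallings, Topology of finite graphs, Invent. Math. 71 (1983), 551--565.

\bibitem{bestvina}
M. Bestvina, A Bers-like proof of the existence of train tracks for free group
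automorphisms, Fund. Math. 214 (2011), 1--12.

\bibitem{bfh97}
M. Bestvina, M. Feighn, M. Handel, Laminations, trees, and irreducible automorphisms
of free groups, Geom. Funct. Anal. 7 (1997), 215--244.

\bibitem{bfh00}
M. Bestvina, M. Feighn, M. Handel, The Tits alternative for $\Out(F_n)$. I. Dynamics
of exponentially-growing automorphisms, Ann. of Math. (2) 151 (2000), 517--623.

\bibitem{fm}
S. Francaviglia, A. Martino, Metric properties of outer space, Publ. Mat. 55 (2011),
433--473.

\bibitem{cooper}
D. Cooper, Automorphisms of free groups have finitely generated fixed point sets,
J. Algebra 111 (1987), 453--456.

\bibitem{gs}
S.~M. Gersten, J.~R. Stallings, Irreducible outer automorphisms of a free group,
Proc. Amer. Math. Soc. 111 (1991), 309--314.

\bibitem{fw}
N.~J. Fine, H.~S. Wilf, Uniqueness theorems for periodic functions, Proc. Amer.
Math. Soc. 16 (1965), 109--114.

\bibitem{hk}
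M. Hull, I. Kapovich, Counting conjugacy classes in $\Out(F_N)$, Bull. Aust. Math.
Soc. 97 (2018), 412--421.

\bibitem{choi}
I. Choi, Acylindrically hyperbolic groups and counting problems, arXiv:2504.20985.

\bibitem{dy}
L. Ding, W. Yang, Growth gaps and exponential genericity in acylindrically
hyperbolic groups, arXiv:2607.25578.

\end{thebibliography}
\end{document}
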